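\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title{Recognition of convexity from phaseless data\\ and the planar covariogram problem for measurable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether a planar convex inclusion can have the same phaseless Born data as a non-convex one. These data are the modulus of the Fourier transform of the characteristic function, or equivalently the covariogram. We show that it cannot, with no assumption on the regularity or topology of the competing set. The proof rests on a sharp inequality between two areas computed from the covariogram, in which equality holds exactly for convex sets. It follows that every planar convex body is determined by its covariogram, up to translation and point reflection, among all measurable sets. We also prove H\"older stability: a measurable set whose covariogram is within $\eps$ of that of a convex body is within $C\eps^{1/32}$ of a convex body in measure, with an absolute constant. The estimate is then transferred to noisy far-field intensities of a weak scatterer at one wave number.
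\end{abstract}

\section{Introduction}

In optics, X-ray diffraction and high-frequency radar, a detector records the intensity of a scattered wave and loses its phase. Prior knowledge about the target is commonly used to replace the missing information, and convexity is one of the simplest such assumptions. It is therefore natural to ask whether the intensities themselves can certify that the target is convex.

Consider an inclusion $E\subset\R^2$ of constant contrast $\tau>0$, governed by
\begin{equation}\label{helm}
\Delta u+k^2(1+\tau\chi_E)u=0 ,
\end{equation}
where $u$ is the sum of a plane wave and an outgoing field. In the Born approximation the far-field intensities are samples of $|\widehat{\chi_E}|^2$. This function is the Fourier transform of the \emph{covariogram}
\[
g_E(x)=|E\cap(E+x)|,
\]
which is unchanged by translations and point reflections of $E$.

Matheron \cite{Ma} asked whether these are the only ambiguities among convex bodies. The answer is positive in the plane, by Averkov and Bianchi \cite{AB}, and in $\R^3$, by the recent work of Liu, Lu, Sun and Yang \cite{LLSY}. It is negative in dimension four and higher \cite{B05}, though positive there among sufficiently smooth bodies of positive curvature \cite{B16}. Convergent reconstruction algorithms are given in \cite{BGK}. All these results assume in advance that the unknown set is convex. Without convexity, different sets may have the same covariogram; see \cite{GGZ}, and \cite{XX} for unions of intervals.

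This leaves the question of whether a non-convex set can have the covariogram of a convex body. For a centrally symmetric body the Brunn--Minkowski inequality rules this out. For a general planar body, Benassi, Bianchi and D'Ercole \cite{BBD} ruled it out for two classes of competitors: regular compact sets whose interior has at most two components, and compact sets bounded by finitely many disjoint polygons. We refer to \cite{Bs} for a survey. As far as we know, the planar question has remained open for general sets.

In this work we settle the planar question for all measurable sets. We give an explicit test for convexity in terms of $g_E$ (Theorem \ref{test}) and deduce uniqueness among all measurable sets (Corollary \ref{unique}). We then prove that convexity is recognized in a H\"older stable way (Theorem \ref{stab}). The stability estimate requires no bound on the perimeter, the diameter or the number of components of the unknown set. Our method is planar, and we do not settle the question in higher dimensions.

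The strategy resembles the analysis of phaseless domain reconstruction by Ammari, Chow and Zou \cite{ACZ}. For a perturbed disc, they observe that the intensities are linear in the boundary perturbation to first order, and that this linear part holds only half of the phased information. They supply the other half by a constraint that every actual boundary satisfies, and they discard the scales that lie below the noise. In place of a reference disc, we compare the set with its own small translates. The first-order term is again linear in the boundary, and it gives only the even half of the distribution of normals. Our constraint is that boundary curves are closed, so that two of them cannot cross at just one point. The even half fixes the total number of crossings between the boundary and its translates, while the constraint forces two crossings wherever $\nabla g_E\ne0$. For the data of a convex body, these two counts leave no room for a second boundary curve. The comparison of the slope of $g_E$ at the origin with the size of its support, which handles a single curve, is already used in \cite{BBD}.

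Section \ref{sec2} reviews the first-order behaviour of the covariogram, and section \ref{sec3} counts the crossings. The convexity test and the uniqueness result are derived in section \ref{sec4}. Section \ref{sec5} contains the stability analysis, which is applied to far-field data in section \ref{sec6}. Some exact examples are given in section \ref{sec7}.

\section{Review of the covariogram and its sensitivity analysis}\label{sec2}

All sets are Lebesgue measurable subsets of $\R^2$ of finite area. A convex body is a compact convex set with interior points. We write $B_r$ for the closed disc of radius $r$ about the origin and $de$ for arc length on the unit circle $S^1$. The notation $X\lesssim Y$ means $X\le CY$ with an absolute constant $C$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. Directly from the definition,
\begin{equation}\label{basic}
\|\chi_E(\cdot+x)-\chi_E\|_{1}=2\big(g_E(0)-g_E(x)\big),\qquad
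\|g_E-g_F\|_\infty\le2|E\triangle F| .
\end{equation}

\subsection{The first-order term}

If $E$ has finite perimeter, with reduced boundary $\partial^*E$ and normal $\nu$, we set
\[
b_E(x)=\frac12\int_{\partial^*E}|x\cdot\nu|\,ds .
\]
This is the support function of a centrally symmetric convex set $\Pi E$, the projection body of $E$. It is linear in the boundary and does not see the sign of $\nu$. Since $\int_{S^1}|e\cdot\nu|\,de=4$, we have
\begin{equation}\label{per}
\Per(E)=\frac12\int_{S^1}b_E(e)\,de .
\end{equation}
The following result is due to Matheron for convex bodies and to Galerne \cite{Ga} in general.

\begin{Theorem}\label{galerne}
A set $E$ has finite perimeter if and only if $g_E$ is Lipschitz. In this case, for every $x\in\R^2$,
\[
g_E(0)-g_E(x)\le b_E(x),\qquad \lim_{t\to0^+}\frac{g_E(0)-g_E(tx)}{t}=b_E(x).
\]
\end{Theorem}

In particular, $g_E$ determines whether $E$ has finite perimeter, and if so it determines $\Pi E$.

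\subsection{The covariogram of a convex body}

Let $K$ be a convex body and $DK=K-K$. For $e\in S^1$, the number $b_K(e)$ is the length of the projection of $K$ onto $e^\perp$. Hence $\Pi K$ is $DK$ rotated by a right angle, and
\begin{equation}\label{PiD}
|\Pi K|=|DK|,\qquad \Per(DK)=2\Per(K).
\end{equation}
Let $\rho(e)$ be the length of the longest chord of $K$ parallel to $e$; this is the radial function of $DK$. Let $\mu_e(t)$ be the measure of the set of lines parallel to $e$ whose chord is longer than $t$. The chord length is a concave function on an interval of length $b_K(e)$. Therefore, for $0\le r,t\le\rho(e)$,
\begin{equation}\label{chord}
g_K(re)=\int_r^{\rho(e)}\mu_e(t)\,dt,\qquad \mu_e(t)\ge b_K(e)\Big(1-\frac{t}{\rho(e)}\Big).
\end{equation}
It follows that $\nabla g_K\neq0$ almost everywhere in $DK$, while $g_K=0$ outside $DK$.

We call $K$ \emph{normalized} if $B_1\subset K\subset B_2$. By John's theorem every convex body has a normalized affine image. For such a body $b_K(e)$ and $\rho(e)$ lie in $[2,4]$, and \eqref{chord} gives
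\begin{align}
g_K(0)-g_K(re)&\ge r\,b_K(e)-r^2 && (0\le r\le2),\label{slope}\\
g_K(re)-g_K(r'e)&\ge\tfrac14(r'-r)^2 && (0\le r\le r'\le\rho(e)).\label{strict}
\end{align}

Suppose now that $A$ has finite perimeter and $\|g_A-g_K\|_\infty\le\eta$. By Theorem \ref{galerne} and \eqref{slope}, $b_A(e)\ge b_K(e)-r-2\eta/r$ for $0<r\le2$. We take $r=\sqrt\eta$ when $0<\eta\le4$. For $\eta>4$ the bound below is trivial, because $b_K\le4$ on $S^1$. With \eqref{per}, this gives the following lemma.

\begin{Lemma}\label{lower}
Let $K$ be normalized, and let $A$ have finite perimeter with $\|g_A-g_K\|_\infty\le\eta$. Then
\[
b_A(e)\ge b_K(e)-3\sqrt\eta\quad(e\in S^1),\qquad \Per(A)\ge\Per(K)-3\pi\sqrt\eta .
\]
\end{Lemma}

\section{Crossings of a boundary with its translates}\label{sec3}

We use the structure theorem of Ambrosio, Caselles, Masnou and Morel \cite{ACMM} in the following form.

\begin{Theorem}\label{jordan}
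Let $E\subset\R^2$ have finite perimeter and finite positive area. There are finitely or countably many rectifiable Jordan curves $\Gamma_i$, with interiors $D_i$ and lengths $\ell_i=\Per(D_i)$, and signs $\sigma_i=\pm1$, such that
\[
\chi_E=\sum_i\sigma_i\chi_{D_i}\quad\text{a.e.},\qquad \Per(E)=\sum_i\ell_i .
\]
\end{Theorem}

The isoperimetric inequality $4\pi|D_i|\le\ell_i^2$ shows that $\sum_i|D_i|<\infty$. We fix such a decomposition and define the \emph{crossing number}
\[
N(x)=\sum_{i,j}N_{ij}(x),\qquad N_{ij}(x)=\#\big(\Gamma_i\cap(\Gamma_j+x)\big).
\]

\subsection{The total number of crossings}

Let $\gamma_i$ parametrize $\Gamma_i$ by arc length. The triangle inequality gives $b_E\le\sum_ib_{D_i}$. Both sides are continuous, and by \eqref{per} they have the same integral over $S^1$. They are therefore equal:
\[
b_E(x)=\frac12\sum_i\int_0^{\ell_i}|\det(x,\gamma_i'(s))|\,ds .
\]
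Thus $\Pi E$ is, up to a rotation, the Minkowski integral of the segments $[-\gamma_i'/2,\gamma_i'/2]$. The formula for the area of a zonoid \cite[Section 5.3]{Sc} reads
\[
|\Pi E|=\frac12\sum_{i,j}\iint|\det(\gamma_i'(s),\gamma_j'(t))|\,ds\,dt .
\]
By the area formula for the Lipschitz map $(s,t)\mapsto\gamma_i(s)-\gamma_j(t)$, each double integral equals $\int N_{ij}\,dx$. This is the translative version of Poincar\'e's formula \cite{Sa}. We conclude that the integral of $N$ is determined by the phaseless data.

\begin{Lemma}\label{total}
It holds that $\int_{\R^2}N(x)\,dx=2|\Pi E|$.
\end{Lemma}

\subsection{The constraint of closedness}

Let $D$ and $D'$ be Jordan domains whose rectifiable boundaries $\Gamma$ and $\Gamma'$ have at most one common point. Then $\Gamma'\setminus\Gamma$ is connected, so either $\Gamma'\subset\overline D$ or $\Gamma'\cap D=\emptyset$. In the first case the exterior of $D$ is connected, unbounded and disjoint from $\Gamma'$, whence $D'\subset\overline D$. In the second case $D\subset D'$ or $D\cap D'=\emptyset$. In all cases $|D\cap D'|$ equals $0$ or $\min(|D|,|D'|)$.

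We apply this to the functions
\[
g_{ij}(x)=|D_i\cap(D_j+x)|,\qquad 0\le g_{ij}\le m_{ij}:=\min(|D_i|,|D_j|).
\]
If $N_{ij}(x)\le1$, then $g_{ij}(x)\in\{0,m_{ij}\}$, so $x$ is a global extremum of $g_{ij}$. Each $g_{ij}$ is Lipschitz. As it is a convolution, the derivative may be placed on either factor, and
\begin{equation}\label{grad}
\|\nabla g_{ij}\|_1\le\min(\ell_i|D_j|,\ell_j|D_i|)\le m_{ij}(\ell_i+\ell_j).
\end{equation}
The series $g_E=\sum_{i,j}\sigma_i\sigma_jg_{ij}$ therefore converges in $W^{1,1}(\R^2)$. Almost everywhere on $\{N\le1\}$ all the gradients $\nabla g_{ij}$ vanish, and hence so does $\nabla g_E$.

Finally, let $x\in D_i-D_i$ and $x\ne0$. Since $D_i$ is open and bounded, $0<g_{ii}(x)<|D_i|$, which forces $N_{ii}(x)\ge2$. We collect these facts, writing
\[
\Omega_E=\{x:\ g_E\text{ is differentiable at }x\text{ and }\nabla g_E(x)\ne0\}.
\]

\begin{Lemma}\label{closed}
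\begin{enumerate}
\item[(a)] If $N_{ij}(x)\le1$, then $g_{ij}(x)\in\{0,m_{ij}\}$.
\item[(b)] $N\ge2$ almost everywhere on $\Omega_E$.
\item[(c)] $N_{ii}\ge2$ on $(D_i-D_i)\setminus\{0\}$.
\end{enumerate}
\end{Lemma}

\subsection{A single curve and its convex hull}

Let $D$ be a Jordan domain with rectifiable boundary $\Gamma$ of length $\ell$. Let $H$ be its closed convex hull and $d$ its diameter. We estimate $|H\setminus D|$ in terms of $\ell-\Per(H)$.

For $e\in S^1$ and $q\in e^\perp$, let $n(e,q)$ be the number of points of $\Gamma$ on the line $q+\R e$. Then $\int n(e,q)\,dq=2b_D(e)$. A line through the interior of $H$ has points of $D$ on both sides. It therefore meets $D$, and has $n\ge2$. This shows that $b_H\le b_D$. By \eqref{per}, it also shows that
\begin{equation}\label{badlines}
\iint\chi_{\{n\ge4\}}\,dq\,de\le\frac12\int_{S^1}2(b_D-b_H)\,de=2\big(\ell-\Per(H)\big).
\end{equation}

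Take $z$ in the interior of $H$ but not in $\overline D$. The directions from $z$ to the points of $D$ form a connected open set $A\subset S^1$, of length $\alpha>\pi$. If $A$ is a proper arc, let $v$ be the direction opposite to its midpoint. Then $(y-z)\cdot v\le d\sin\frac{\alpha-\pi}2$ for all $y\in D$, so that
\[
\dist(z,\partial H)\le\frac d2(\alpha-\pi).
\]
This bound is trivially true if $A=S^1$. The set $A\cap(-A)$ thus has length at least $2(\alpha-\pi)\ge4\dist(z,\partial H)/d$. For each $e$ in this set, the line $z+\R e$ meets $D$ on both sides of $z$, and so meets $\Gamma$ at least four times. Fubini's theorem and \eqref{badlines} give
\[
\frac4d\int_{H\setminus D}\dist(z,\partial H)\,dz\le2d\big(\ell-\Per(H)\big).
\]
The points of $H$ within distance $s$ of $\partial H$ have area at most $s\Per(H)\le\pi ds$. Hence, for every $s>0$,
\[
|H\setminus D|\le\pi ds+\frac{d^2}{2s}\big(\ell-\Per(H)\big).
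\]
Optimizing in $s$, we arrive at the following result.

\begin{Lemma}\label{hull}
With the above notation, $\Pi H\subset\Pi D$ and $|H\setminus D|\le4d^{3/2}\big(\ell-\Per(H)\big)^{1/2}$.
\end{Lemma}

\section{A phaseless convexity test and uniqueness}\label{sec4}

Let $E$ have finite perimeter and positive area. Lemmas \ref{total} and \ref{closed}(b) give
\begin{equation}\label{key}
2|\Omega_E|\le\int_{\R^2}N\,dx=2|\Pi E| .
\end{equation}
If $E$ is a convex body, then $\Omega_E=DE$ up to a null set by \eqref{chord}, and \eqref{PiD} shows that equality holds.

Conversely, suppose that equality holds in \eqref{key}. Then $N\le2$ almost everywhere. If the decomposition contained two curves, Lemma \ref{closed}(c) would give $N\ge N_{11}+N_{22}\ge4$ in a punctured neighbourhood of the origin. So there is only one curve, and $E=D_1$ up to a null set.

Let $H$ be the closed convex hull of $D_1$. Since $g_E$ vanishes outside $DH$, we obtain from \eqref{PiD} and Lemma \ref{hull} that
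\[
|\Pi E|=|\Omega_E|\le|DH|=|\Pi H|\le|\Pi E| .
\]
The convex bodies $\Pi H\subset\Pi E$ have the same area, and hence coincide. By \eqref{per}, $\Per(H)=\ell_1$, and Lemma \ref{hull} yields $|H\setminus D_1|=0$. We have proved our first main result.

\begin{Theorem}\label{test}
Every set $E\subset\R^2$ of finite perimeter and finite positive area satisfies
\[
\big|\{\nabla g_E\neq0\}\big|\le|\Pi E| .
\]
Equality holds if and only if $E$ agrees with a convex body up to a null set.
\end{Theorem}

Both sides depend only on $g_E$. Together with Theorem \ref{galerne}, this leads to the following test for exact data.

\medskip
\noindent\textbf{Algorithm 1.} Given $|\widehat{\chi_E}|$ for a measurable set $E$ of finite positive area.
\begin{enumerate}
\item Compute $g_E$ as the inverse Fourier transform of $|\widehat{\chi_E}|^2$. If $g_E$ is not Lipschitz, then $E$ is not convex.
\item Compute $b_E$ from the one-sided derivatives of $g_E$ at the origin, and from it the area of $\Pi E$.
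\item The set $E$ is convex, up to a null set, precisely when this area equals that of $\{\nabla g_E\ne0\}$.
\end{enumerate}

Now let $K$ be a convex body, and let $f$ be integrable with $0\le f\le1$ and $|\widehat f|=|\widehat{\chi_K}|$. The value at the origin and Plancherel's theorem give $\int f=|K|=\int f^2$. Hence $f=\chi_E$ for some set $E$, and $g_E=g_K$. Since $K$ passes the test, so does $E$. The theorem of Averkov and Bianchi \cite{AB} states that two planar convex bodies with the same covariogram differ by a translation and possibly a point reflection. Applying it, we obtain the following.

\begin{Corollary}\label{unique}
Let $K\subset\R^2$ be a convex body. If $E$ is a measurable set of finite area with $g_E=g_K$, then $E$ is a translate of $K$ or of $-K$, up to a null set. More generally, every integrable $f:\R^2\to[0,1]$ with $|\widehat f|=|\widehat{\chi_K}|$ is almost everywhere the characteristic function of such a translate.
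\end{Corollary}

\section{Stability of the recognition of convexity}\label{sec5}

Algorithm 1 cannot be applied to perturbed data, because neither of the two areas depends continuously on $g_E$. We now show that its conclusion is stable all the same. In sections \ref{reg}--\ref{single}, $K$ is normalized and $E$ is any measurable set with
\[
\|g_E-g_K\|_\infty\le\lambda^4 ,
\]
where $\lambda>0$ is smaller than a suitable absolute constant. Our aim is to find a convex body $H$ with $|E\triangle H|\lesssim\lambda^{1/8}$.

\subsection{Regularization of the unknown set}\label{reg}

We first replace $E$ by a smooth set of almost the right perimeter. Put $\delta=\lambda^2$ and $f=\chi_E*\varphi_\delta$, where $\varphi_\delta$ is a standard nonnegative mollifier supported in $B_\delta$. By \eqref{basic} and Theorem \ref{galerne},
\begin{equation}\label{modulus}
\|\chi_E(\cdot+x)-\chi_E\|_1\le2b_K(x)+4\lambda^4\le8|x|+4\lambda^4 .
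\end{equation}
Hence $\|f-\chi_E\|_1\lesssim\delta$. Since $\partial_e^2\varphi_\delta$ has mean zero, \eqref{modulus} also gives $\|\partial_e^2f\|_1\lesssim1/\delta$ for $e\in S^1$. Taylor's formula with step $s=\lambda^3$ then yields
\[
\|\partial_ef\|_1\le\frac1s\|f(\cdot+se)-f\|_1+\frac s2\|\partial_e^2f\|_1\le2b_K(e)+C\lambda .
\]
Integrating over $e$ and using \eqref{per}, we get $\|\nabla f\|_1\le\Per(K)+C\lambda$.

For $0<t<1$ let $U_t=\{f>t\}$ and $v(t)=|U_t\triangle E|$, and set
\[
\psi(t)=\Per(U_t)-\Per(K)+3\pi\big(\lambda^4+2v(t)\big)^{1/2}.
\]
Lemma \ref{lower} and \eqref{basic} show that $\psi\ge0$. Moreover $\int_0^1v\,dt=\|f-\chi_E\|_1\lesssim\lambda^2$. The coarea formula and the Cauchy--Schwarz inequality therefore give $\int_0^1\psi\,dt\lesssim\lambda$. By Markov's inequality and Sard's theorem, there is a regular value $t$ of $f$ with $v(t)\lesssim\lambda^2$ and $\psi(t)\lesssim\lambda$. Since $f$ tends to zero at infinity, $U=U_t$ is bounded. This proves the next lemma.

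\begin{Lemma}\label{smooth}
There is a bounded open set $U$, whose boundary consists of finitely many disjoint smooth Jordan curves, such that
\[
|U\triangle E|\lesssim\lambda^2,\qquad \Per(U)\le\Per(K)+C\lambda .
\]
\end{Lemma}

\subsection{Estimation of the number of curves}

Let $\Gamma_i$ be the boundary curves of $U$, numbered so that $|D_1|\ge|D_2|\ge\cdots$. Any two of the $D_i$ are disjoint or strictly nested. We have $\chi_U=\sum_i\sigma_i\chi_{D_i}$ almost everywhere, with signs that alternate along each nested chain and begin with $+1$.

For $a>0$, deleting the terms with $|D_i|\le a$ cuts off the end of each chain. What is left is the characteristic function of a set $U^a$, bounded by the remaining curves. Let $p(a)$ be the total length of the deleted curves. The isoperimetric inequality gives $|D_i|\le\sqrt a\,\ell_i$ for each of them, so that
\[
|U^a\triangle U|\le\sqrt a\,p(a),\qquad \Per(U^a)=\Per(U)-p(a).
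\]
We apply Lemma \ref{lower} to $U^a$ and compare the result with Lemma \ref{smooth}. This gives $p(a)\lesssim\lambda+(\sqrt a\,p(a))^{1/2}$, and consequently
\begin{equation}\label{small}
p(a)\lesssim\lambda+\sqrt a,\qquad |U^a\triangle E|\lesssim\lambda^2+a .
\end{equation}

Let $a\ge\lambda^2$. A curve with $a<|D_i|\le4a$ has length at least $\sqrt a$, while $p(4a)\lesssim\sqrt a$. The number of such curves is therefore bounded by an absolute constant. All the areas $|D_i|$ are bounded, because $\Per(U)\lesssim1$. Summing over $a=4^m\lambda^2$, $m\ge0$, we obtain the following for the set $W=U^{\lambda^2}$.

\begin{Lemma}\label{few}
The boundary of $W$ consists of the curves $\Gamma_1,\dots,\Gamma_L$, where $1\le L\lesssim\log(1/\lambda)$. Furthermore,
\[
\Per(W)\le\Per(K)+C\lambda,\qquad |W|\ge1,\qquad \eta:=\|g_W-g_K\|_\infty\lesssim\lambda^2 .
\]
\end{Lemma}

\subsection{Estimation of the crossing number}

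From here on, $N$ is the crossing number of $W$. We first bound its integral. The function $b_W-b_K+3\sqrt\eta$ is nonnegative on $S^1$ by Lemma \ref{lower}. Its integral is $O(\lambda)$ by \eqref{per} and Lemma \ref{few}, and its Lipschitz constant is $O(1)$. Its maximum is therefore $O(\sqrt\lambda)$. Hence $\Pi W\subset(1+C\sqrt\lambda)\Pi K$, and Lemma \ref{total} with \eqref{PiD} gives
\begin{equation}\label{upper}
\int_{\R^2}N\,dx\le2|DK|+C\sqrt\lambda .
\end{equation}

Next we show that the set
\[
Z=\{x\in DK:\ N(x)\le1\}
\]
is small. The reason is that $g_W$ takes few values on $Z$, whereas $g_K$ is strictly decreasing along rays. Put
\[
\Phi=\sum_{i,j=1}^L\frac{|\nabla g_{ij}|}{m_{ij}} .
\]
By \eqref{grad}, $\int\Phi\,dx\le2L\Per(W)\lesssim L$.

For almost every $e\in S^1$, the derivative of each function $r\mapsto g_{ij}(re)$ is bounded in modulus by $|\nabla g_{ij}(re)|$ for almost every $r>0$. Fix such an $e$. Suppose that $re$ and $r'e$ lie in $Z$, with $r<r'$, and that $g_W(re)\ne g_W(r'e)$. By Lemma \ref{closed}(a), some quotient $g_{ij}/m_{ij}$ equals $0$ at one of these points and $1$ at the other. Thus $\int_r^{r'}\Phi(te)\,dt\ge1$. It follows that, for $r_0>0$, the function $g_W$ takes at most
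\[
1+\int_{r_0}^\infty\Phi(te)\,dt
\]
distinct values on $Z\cap\{re:r\ge r_0\}$.

If instead $g_W(re)=g_W(r'e)$, then \eqref{strict} gives $(r'-r)^2\le8\eta$. Each value is therefore taken only within an interval of length $O(\lambda)$. Integrating in polar coordinates and using $DK\subset B_4$, we find
\[
|Z|\lesssim r_0^2+\lambda\Big(1+\frac1{r_0}\int_{\R^2}\Phi\,dx\Big)\lesssim r_0^2+\lambda\Big(1+\frac L{r_0}\Big).
\]
With $r_0=\lambda^{1/4}$ and Lemma \ref{few}, this becomes $|Z|\lesssim\sqrt\lambda$. We now integrate the pointwise inequality
\[
N\ge2\chi_{DK\setminus Z}+2\chi_{\{N\ge4\}}
\]
and compare with \eqref{upper}. The outcome is a quantitative version of the bound $N\le2$ used in section \ref{sec4}.

\begin{Lemma}\label{four}
It holds that $|\{N\ge4\}|\lesssim\sqrt\lambda$.
\end{Lemma}

\subsection{Reduction to a single curve}\label{single}

By the isoperimetric inequality,
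\[
1\le|W|\le\sum_{i=1}^L|D_i|\le|D_1|^{1/2}\Per(W),
\]
so $|D_1|$ is bounded below by an absolute constant. Theorem \ref{galerne} gives $g_{11}(x)\ge|D_1|-\ell_1|x|/2$. Hence $D_1-D_1\supset B_c$ for some absolute $c>0$.

Suppose that $L\ge2$. The diameter of $D_2$ is at most $\Per(W)/2$, so $D_2$ is covered by a bounded number of discs of radius $c/2$. One of these discs meets $D_2$ in a set $A$ with $|D_2|\lesssim|A|$. The set $A-A$ has area at least $|A|$, and it lies both in $D_2-D_2$ and in $B_c$. By Lemma \ref{closed}(c), $N\ge4$ on $(A-A)\setminus\{0\}$. Lemma \ref{four} now shows that $|D_2|\lesssim\sqrt\lambda$.

We apply \eqref{small} with $a=|D_2|$ if $L\ge2$, and with $a=\lambda^2$ if $L=1$. As $\lambda$ is small, $a<|D_1|$ and $U^a=D_1$. Thus
\begin{equation}\label{one}
|E\triangle D_1|\lesssim\sqrt\lambda,\qquad \eta_1:=\|g_{D_1}-g_K\|_\infty\lesssim\sqrt\lambda .
\end{equation}

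Let $H$ be the closed convex hull of $D_1$. By \eqref{strict} with $r'=\rho(e)\ge2$, we have $g_K(re)>\eta_1$ whenever $0\le r<(1-\sqrt{\eta_1})\rho(e)$. At these points $g_{D_1}>0$. Therefore $DH\supset(1-\sqrt{\eta_1})DK$, and \eqref{PiD} gives
\[
\Per(H)\ge(1-\sqrt{\eta_1})\Per(K).
\]
On the other hand, $\ell_1\le\Per(K)+C\lambda$. So $\ell_1-\Per(H)\lesssim\lambda^{1/4}$, and Lemma \ref{hull} yields $|H\setminus D_1|\lesssim\lambda^{1/8}$. Together with \eqref{one}, this proves $|E\triangle H|\lesssim\lambda^{1/8}$.

\subsection{The stability estimate}

It remains to remove the normalization. For an invertible linear map $T$ we have $g_{TE}(Tx)=|\det T|\,g_E(x)$. The ratios $\|g_E-g_K\|_\infty/|K|$ and $|E\triangle H|/|K|$ are therefore affine invariants. Suppose that the first is at most $\eps\le1$. If $\eps$ is small, we normalize $K$ and apply the above with $\lambda^4=4\pi\eps$. If $\eps$ is bounded below, we may simply take $H=K$, since $|E\triangle K|\le3|K|$. This gives our second main result.

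\begin{Theorem}\label{stab}
There is an absolute constant $C$ with the following property. Let $K\subset\R^2$ be a convex body, $E$ a measurable set of finite area, and $0<\eps\le1$. If $\|g_E-g_K\|_\infty\le\eps|K|$, then there is a convex body $H$ with
\[
|E\triangle H|\le C\eps^{1/32}|K| .
\]
\end{Theorem}

We do not claim that the exponent is optimal.

The theorem controls the distance from $E$ to the class of convex bodies. It also gives convergence to $K$ itself, without a rate. Suppose that $g_{E_n}\to g_K$ uniformly, and let $H_n$ be convex bodies with $|E_n\triangle H_n|\to0$. Then $g_{H_n}\to g_K$ uniformly. If $d_n$ is the diameter of $H_n$ and $e_n$ is its direction, convexity gives
\[
g_{H_n}(re_n)\ge(1-r/d_n)^2|H_n|\qquad(0\le r\le d_n).
\]
Since $g_K$ has compact support, the $d_n$ are bounded. By Blaschke's selection theorem, after translations every subsequence of $(H_n)$ has a further subsequence that converges to a convex body with covariogram $g_K$. That body is a translate of $\pm K$ by \cite{AB}.

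\begin{Corollary}
If $K\subset\R^2$ is a convex body and $g_{E_n}\to g_K$ uniformly, then
\[
\inf_{y\in\R^2,\ \pm}|E_n\triangle(\pm K+y)|\to0 .
\]
\end{Corollary}

\section{Resolution analysis for far-field intensities}\label{sec6}

We return to \eqref{helm}, with $E\subset B_1$, $k\ge1$ and incident field $u^i(x)=e^{ik\theta\cdot x}$. Up to a known factor, the far-field pattern in the direction $\omega\in S^1$ is
\[
A_E(\theta,\omega)=\tau k^2\int_Ee^{-ik\omega\cdot y}u(y)\,dy,
\]
where $u$ solves the Lippmann--Schwinger equation
\[
u(x)=u^i(x)+\frac{i\tau k^2}4\int_EH_0^{(1)}(k|x-y|)\,u(y)\,dy .
\]
Since $|H_0^{(1)}(t)|\lesssim t^{-1/2}$ for $t>0$, the integral operator has norm $O(\tau k^{3/2})$ on $L^\infty(B_1)$. If $\tau k^{3/2}$ is below an absolute constant $c_0$, the Neumann series gives
\[
\frac{A_E(\theta,\omega)}{\tau k^2}=\widehat{\chi_E}\big(k(\omega-\theta)\big)+O(\tau k^{3/2}),
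\qquad \widehat{\chi_E}(\xi)=\int_Ee^{-i\xi\cdot y}\,dy .
\]

Suppose that the data of $E$ agree with those of a convex body $K\subset B_1$ up to a noise level $\sigma\ge0$:
\begin{equation}\label{noise}
\big|\,|A_E(\theta,\omega)|-|A_K(\theta,\omega)|\,\big|\le\sigma\tau k^2\qquad(\theta,\omega\in S^1).
\end{equation}
Put $\kappa=\sigma+\tau k^{3/2}$. We may assume $\kappa\le1$, as the estimate below is trivial otherwise. The vectors $k(\omega-\theta)$ fill $B_{2k}$, so $|\widehat{\chi_E}|$ and $|\widehat{\chi_K}|$ differ by $O(\kappa)$ on that disc. In particular, the areas $|E|$ and $|K|$ differ by $O(\kappa)$.

We keep only the frequencies below $R=\min(k,\kappa^{-1/2})$. The Cauchy--Schwarz inequality and Plancherel's theorem give
\begin{equation}\label{low}
\int_{B_R}\big|\,|\widehat{\chi_E}|^2-|\widehat{\chi_K}|^2\big|\,d\xi\lesssim\kappa R .
\end{equation}
To treat the higher frequencies, we use
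\[
\frac1{(2\pi)^2}\int_{\R^2}\big(1-\cos(x\cdot\xi)\big)|\widehat{\chi_K}(\xi)|^2\,d\xi=g_K(0)-g_K(x)\le2|x| .
\]
We average this over $|x|=1/R$. Since $\sup_{t\ge1}J_0(t)<1$, we obtain $\int_{|\xi|>R}|\widehat{\chi_K}|^2\,d\xi\lesssim1/R$. The total energies of $\widehat{\chi_E}$ and $\widehat{\chi_K}$ are $(2\pi)^2|E|$ and $(2\pi)^2|K|$, and they differ by $O(\kappa)$. By \eqref{low}, the energy of $\widehat{\chi_E}$ outside $B_R$ is then $O(1/R+\kappa R)$. Fourier inversion now yields
\[
\Delta:=\|g_E-g_K\|_\infty\lesssim\frac1R+\kappa R\lesssim\frac1k+\sqrt\kappa .
\]
If $\Delta\le|K|$, we apply Theorem \ref{stab}. Otherwise we take $H=K$, for which $|E\triangle H|\le3\Delta\lesssim\Delta^{1/32}$. We summarize as follows.

\begin{Theorem}
Let $E\subset B_1$ be measurable and $K\subset B_1$ a convex body. Assume that $k\ge1$, $\tau k^{3/2}\le c_0$, and that \eqref{noise} holds. Then there is a convex body $H$ such that
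\[
|E\triangle H|\le C\Big(\frac1k+\big(\sigma+\tau k^{3/2}\big)^{1/2}\Big)^{1/32},
\]
where $c_0$ and $C$ are absolute constants.
\end{Theorem}

\section{Examples}\label{sec7}

\textbf{Example 1.} Let $E$ consist of two discs of radii $1$ and $r\le1$, whose centres are more than $3+r$ apart. Then $\Pi E=B_{2+2r}$. Up to a null set, $\Omega_E$ is the disjoint union of $B_2$ and two annuli with radii $1-r$ and $1+r$. Hence
\[
|\Pi E|-|\Omega_E|=4\pi r^2 ,
\]
which is the area of the set $B_{2r}$ on which $N=4$. The support of $g_E$ has area $4\pi+2\pi(1+r)^2$. This equals $|\Pi E|$ for $r=\sqrt2-1$ and exceeds it for smaller $r$. So $\{\nabla g_E\ne0\}$ cannot be replaced by the support of $g_E$ in Theorem \ref{test}.

\medskip
\noindent\textbf{Example 2.} The domains with polar boundary $r=r_0(1+\delta\cos n\theta)$, $0<\delta<1$, are used as test shapes in \cite{ACZ}. Such a domain is convex exactly when $\delta(n^2+1)\le1$. Take $\delta=0.1$. For $n=3$, Corollary \ref{unique} shows that the phaseless Born data determine the domain among all measurable sets, up to translation and point reflection. For $n=5$, Theorem \ref{test} shows that no convex body has the same data.

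\medskip
\noindent\textbf{Example 3.} Bloom's sets $\{0,1,4,10,12,17\}$ and $\{0,1,8,11,13,17\}$ have the same differences, counted with multiplicity, but are not congruent. Placing discs of radius $1/4$ at these points of a line gives two non-congruent smooth planar sets with the same covariogram. Thus the convexity of $K$ cannot be dropped from Corollary \ref{unique}.

\end{document}
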